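\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Hol}{\mathscr{H}}
\newcommand{\Rep}{\mathscr{R}_V(G)}
\newcommand{\sR}{\mathsf{R}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\CYB}{CYB}
\DeclareMathOperator{\br}{br}
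\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}

\title{\sc Strict Quantization of Poisson--Lie Groups on Entire Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a Jordan decomposition for constant solutions of the classical
Yang--Baxter equation: each is the sum of a Belavin--Drinfeld part, a toral part
and a nilpotent part. It follows that every solution in a matrix algebra is
quantized by an $R$-matrix whose entries are exponential polynomials in $\hbar$.
As an application, every Poisson--Lie group admits, up to a covering, a strict
deformation quantization by nuclear Fr\'echet Hopf algebras of entire functions.
All structure maps are holomorphic in $\hbar$ on the whole complex plane.
\end{abstract}

\tableofcontents

\section{Classical $r$-Matrices}

The algebra $\mathscr E(G)$ of entire functions on a Lie group was introduced in
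\cite{HRW} to make a star product on $T^*G$ converge. Heins \cite{He} identified it
with the algebra $\Hol(G_\C)$ of holomorphic functions on the universal
complexification. Here we use such functions to quantize the Poisson structures
that live on the group itself, the Poisson--Lie structures.

Formal quantizations of these always exist, by Etingof and Kazhdan \cite{EK}. For
numerical values of $\hbar$, the literature known to us treats particular
families. These include the standard quantum groups and their holomorphic
completions \cite{PS}, the Belavin--Drinfeld structures \cite{ESS}, linear
Poisson structures \cite{ESW}, skew solutions for which the formal twist
terminates \cite[Sec.~5]{EG}, and the Giaquinto--Zhang twists \cite{EHW}. The
convergent approach to quantization has generally proceeded example by example,
see \cite{Wa,EHW}. We show that the Belavin--Drinfeld case and the terminating
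case, joined by an abelian twist, already account for all Lie bialgebras.

Lie algebras are complex and finite-dimensional, and
$x\wedge y=x\otimes y-y\otimes x$. If $r=\sum a_i\otimes b^i\in\fa\otimes\fa$ is
written with the least number of terms, the $a_i$ are its \emph{left legs} and the
$b^i$ its \emph{right legs}. We call $r$ an \emph{$r$-matrix on $\fa$} if
\[
 \CYB(r)=[r_{12},r_{13}]+[r_{12},r_{23}]+[r_{13},r_{23}]=0
\]
and $\Omega=r+r_{21}$ is $\fa$-invariant. The canonical element of the double
$\fd=\fg\oplus\fg^*$ of a Lie bialgebra $\fg$ is an $r$-matrix. Conversely, the left
legs of any solution of $\CYB(r)=0$ span a Lie bialgebra, and $r$ is the image of
the canonical element under a Lie algebra morphism from its double
\cite{RS}, \cite[Sec.~5]{EK}. Hence every solution in $\End(V)^{\otimes 2}$ is an
$r$-matrix on the algebraic hull of its legs.

A subalgebra of $\End(V)$ is \emph{toral} if it is simultaneously diagonalizable.
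A tensor in $\End(V)^{\otimes2}$ is \emph{nilpotent} if it lies in $F^1$ for the
filtration induced by some finite decreasing $\mathbb Z$-filtration $F^\bullet V$.

\begin{theorem}[Decomposition]\label{thm:Decomposition}
Let $r$ be an $r$-matrix on the Lie algebra $\fa$ of a connected algebraic group
$A\subseteq\GL(V)$. Then $\fa=\fs\oplus\fa'$ with $\fs$ semisimple and $\fa'$
algebraic, and
\[
 r=r_\fs+\Xi+r_n
\]
with the following properties.
\begin{enumerate}
\item[i.)] $r_\fs$ is an $r$-matrix on $\fs$ with nondegenerate symmetric part. Its
stabilizer $\fh_\tau\subseteq\fs$ is toral.
\item[ii.)] $\Xi\in\ft\otimes\ft$ for a toral subalgebra $\ft$ with
$\fh_\tau\subseteq\ft\subseteq\fa'':=\fh_\tau\oplus\fa'$. The legs of $\Xi+\Xi_{21}$
are central in $\fa$.
\item[iii.)] $r_n$ is a nilpotent $r$-matrix on $\fa''$, and it is invariant under $\ft$.
\end{enumerate}
\end{theorem}

An \emph{exponential polynomial} is a finite sum $\sum_j p_j(\hbar)e^{\lambda_j\hbar}$
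with $p_j\in\C[\hbar]$ and $\lambda_j\in\C$.

\begin{theorem}[Exponential polynomials]\label{thm:Exponential}
Let $V$ be finite-dimensional and let $r\in\End(V)^{\otimes2}$ satisfy $\CYB(r)=0$.
Then there is a solution $\sR(\hbar)=1+\hbar r+O(\hbar^2)$ of
$\sR_{12}\sR_{13}\sR_{23}=\sR_{23}\sR_{13}\sR_{12}$ such that all entries of $\sR$ and of
$\sR^{-1}$ are exponential polynomials.
\end{theorem}

Now let $G$ be a connected and simply connected complex Poisson--Lie group with
double $\fd$. Choose a faithful representation $\rho$ of $\fd$ on a
finite-dimensional space $V$ that preserves a nondegenerate bilinear form. One
exists by Ado's theorem, on a space $V_0\oplus V_0^*$. The matrix coefficients of
$\rho$ generate a Hopf algebra $\Rep\subseteq\Hol(G)$, which separates the points of
$G$ modulo the discrete central subgroup $\ker\rho$. It is closed under the Poisson
bracket, since
\begin{equation}\label{eq:Bracket}
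 \{\rho_1,\rho_2\}=\rho_1\rho_2\,r-r\,\rho_1\rho_2 .
\end{equation}
Here $\rho_1=\rho\otimes1$, $\rho_2=1\otimes\rho$, and $r$ is the canonical element
acting on $V\otimes V$.

\begin{theorem}[Strict quantization]\label{thm:Strict}
There is a nuclear Fr\'echet space $\mathscr F$ with
$\Rep\subseteq\mathscr F\subseteq\Hol(G)$, the first inclusion dense and the second
continuous, which carries a Fr\'echet Hopf algebra structure
$(\star_\hbar,1,\Delta_\hbar,\varepsilon_\hbar,S_\hbar)$ for every $\hbar\in\C$, such that:
\begin{enumerate}
\item[i.)] All structure maps are given by power series in $\hbar$ that converge on
all of $\C$. Writing $\star_\hbar=\sum\hbar^nC_n$, for every $R>0$ and every
continuous seminorm $p$ there is a continuous seminorm $q$ with
$\sum_nR^np(C_n(f,g))\le q(f)q(g)$. The same holds for the other maps.
\item[ii.)] At $\hbar=0$ they are the classical operations, and
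$C_1(f,g)-C_1(g,f)=\{f,g\}$.
\item[iii.)] $\Rep$ is a Hopf subalgebra for every $\hbar$. There is a matrix $t$ over
$\Rep$, entire in $\hbar$ and equal to $\rho$ at $\hbar=0$, with
$\Delta_\hbar t_{ij}=\sum_kt_{ik}\otimes t_{kj}$ and
$\sR\,t_1\star_\hbar t_2=t_2\star_\hbar t_1\,\sR$. Here $\sR$ is as in
Theorem~\ref{thm:Exponential}.
\end{enumerate}
\end{theorem}

If $G$ is a simply connected real Poisson--Lie group, we apply the theorem to $G_\C$
and use $\Hol(G_\C)\cong\mathscr E(G)$ from \cite{He}. This gives a strict
quantization on a Fr\'echet algebra continuously included in $\mathscr E(G)$.

\begin{remark}[Scope]
No value of $\hbar$ is excluded, not even those corresponding to roots of unity.
The seminorms of $\mathscr F$ are built from the structure constants, and we make
no claim that they are optimal. We also do not claim that the $C_n$ are
bidifferential, and we do not treat involutions for real forms.
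\end{remark}

The three theorems are proved in Sections~\ref{sec:Decomposition},
\ref{sec:Quantization} and \ref{sec:Convergence}, respectively. The main point in
passing from the second to the third is that our $R$-matrix retains the subgroup
$G$ of the double. This is Proposition~\ref{prop:Eigenforms}.

\section{Decomposition: The Structure of $r$-Matrices}\label{sec:Decomposition}

We begin with two general facts. If $\xi$ is skew and $x$ is any tensor, then
\begin{multline}\label{eq:Cross}
 \CYB(\xi+x)-\CYB(\xi)-\CYB(x)\\
 =[x_{12},\xi_{13}+\xi_{23}]+[\xi_{12}+\xi_{13},x_{23}]+[\xi_{12}+\xi_{32},x_{13}].
\end{multline}
This vanishes when the legs of $\xi$ preserve $x$. Suppose instead that $\xi$ has its
legs in a toral algebra and that $x$ is skew of weight $\mu$. Then \eqref{eq:Cross}
equals $-\xi(\mu)\wedge x$, where $\xi(\mu)=(\mu\otimes1)\xi$.

\begin{lemma}\label{lem:Canonical}
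Every $r$-matrix is preserved by the element $\br(r)=\sum[a_i,b^i]$.
\end{lemma}
\begin{proof}
It suffices to treat the canonical element of a double. Pairing with the two bases
gives $\br(r)=\chi_+-\chi_-$, where $\chi_+\in\fg^*$ and $\chi_-\in\fg$ are the
characters $\tr\ad$ of $\fg$ and of $\fg^*$. A character $\chi\in\fg^*$ normalizes
$\fg$, because $\langle[\chi,x],y\rangle=\chi([x,y])=0$ for $x,y\in\fg$. It
therefore preserves both summands and the pairing, and hence $r$. The same applies
to $\chi_-$.
\end{proof}

Let $A$ and $r$ be as in Theorem~\ref{thm:Decomposition}. Fix a Levi subgroup $L$
and write $\fa=\fl\ltimes\fu$, with $\fu$ the Lie algebra of the unipotent radical.
The image of $\Omega$ in $\fl\otimes\fl$ is a sum $\Omega_\fs+\Omega_\fz$. Here
$\Omega_\fs$ is nondegenerate on a semisimple ideal $\fs$ of $\fl$, and $\Omega_\fz$
has its legs in the center of $\fl$.

\begin{lemma}[Splitting]\label{lem:Splitting}
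The legs of $\Omega_\fz$ are central in $\fa$. If $\fa'$ is the centralizer of $\fs$,
then $\fa=\fs\oplus\fa'$ and $\Omega-\Omega_\fs\in\fa'\otimes\fa'$.
\end{lemma}
\begin{proof}
A form $\eta\in(\fa/\fu)^*$ is $\fu$-invariant, so $(\eta\otimes1)\Omega$ commutes
with $\fu$. Write this element as $x+u$ with $x\in\fl$ and $u\in\fu$. Then
$\ad x=-\ad u$ is nilpotent on $\fu$. As $\eta$ varies, $x$ runs through the span of
the legs of $\Omega_\fs+\Omega_\fz$. This space is spanned by semisimple elements, so
it acts trivially on $\fu$. Thus $\fs$ is an ideal of $\fa$, and the legs of
$\Omega_\fz$ are central. Finally, $\Omega$ has no component in $\fs\otimes\fa'$,
because that space contains no invariants.
\end{proof}

The next result is a normal form in the spirit of Poincar\'e and Dulac. Its first
step is close to the induction in \cite[Sec.~6]{EG}.

\begin{proposition}[Toral and nilpotent parts]\label{prop:Toral}
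Assume $\fs=0$. Then $r=\Xi+r_n$ with $\Xi=\xi+\frac12\Omega_\fz$ and $\xi$ skew. The
legs of $\Xi$ span a toral algebra preserving $r_n$, and $r_n$ is a nilpotent
$r$-matrix.
\end{proposition}
\begin{proof}
\emph{Step 1.} Let $\bar r$ be the skew part of the image of $r$ in $\fl\otimes\fl$.
It satisfies $\CYB(\bar r)=0$. We claim that there are a maximal torus $T\subseteq L$
with Lie algebra $\ft_0$, a cocharacter $\gamma$ of $T$, and $\xi\in\Lambda^2\ft_0$
such that $\bar r-\xi$ has only positive $\gamma$-weights.

We use induction on $\dim L$. The legs of $\bar r$ span a subalgebra $\mathfrak f$.
Suppose that $\mathfrak f$ lies in a proper parabolic subalgebra, defined by a
cocharacter $\gamma_1$. Then $\bar r$ is the sum of its projection to the Levi
factor and terms of positive $\gamma_1$-weight. The projection is again a skew
solution, and induction provides $T$, $\gamma_2$ and $\xi$ for it. We take
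$\gamma=M\gamma_1+\gamma_2$ with $M$ large.

Otherwise $\mathfrak f$ is reductive, by the Borel--Tits theorem. A reductive Lie
algebra spanned by the legs of a skew solution is abelian, by a theorem of
Drinfeld \cite[Sec.~6]{EG}. Then $\mathfrak f$ lies in a Borel subalgebra, so $L$ is
a torus and the claim is trivial.

\emph{Step 2.} Let $\gamma_0$ be the cocharacter of $\GL(V)$ that has weight $j$ on an
$L$-stable complement of $\fu^{j+1}V$ in $\fu^jV$. Filter $V$ by the weights of
$M\gamma_0+\gamma$, with $M$ large, and give $\fa$ and its tensor powers the induced
filtrations. They are finite and $T$-stable, and $F^1\fa$ consists of nilpotent
matrices. With $\Xi=\xi+\frac12\Omega_\fz$ we have $r\equiv\Xi$ modulo $F^1$.

\emph{Step 3.} Call a weight $\mu$ of $T$ resonant if $\xi(\mu)=0$, that is, if $\mu$
vanishes on the legs of $\xi$. Let $x=\sum x_\mu$ be the nonresonant part of $r$. It
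is skew because $\Omega$ is invariant. Suppose $x\in F^k$ with $k\ge1$. By
\eqref{eq:Cross}, the weight $\mu$ part of $\CYB(r)=0$ gives
$\xi(\mu)\wedge x_\mu\in F^{k+1}$.

The trace form is nondegenerate on $\ft_0$. Choose $z\in\ft_0$ such that
$\eta=\tr(z\,\cdot\,)$ satisfies $\eta(\xi(\mu))=1$. The form $\eta$ is $T$-invariant
and vanishes on $F^1\fa$, so the contraction $\iota_\eta$ preserves weights and
filtrations. Hence
\[
 x_\mu=\xi(\mu)\wedge\iota_\eta x_\mu+\iota_\eta\bigl(\xi(\mu)\wedge x_\mu\bigr)
 \equiv\xi(\mu)\wedge y_\mu \pmod{F^{k+1}},
\]
where $y_\mu=\iota_\eta x_\mu\in F^k\fa$ has weight $\mu$. Moreover,
$[y_\mu\otimes1+1\otimes y_\mu,\Xi]=\xi(\mu)\wedge y_\mu$. Conjugating $r$ by
$\exp(-\sum y_\mu)\in A$ therefore moves its nonresonant part into $F^{k+1}$, and it
preserves $r\equiv\Xi$ modulo $F^1$.

After finitely many steps $x=0$. Then $r_n=r-\Xi$ is nilpotent and invariant under
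the legs of $\Xi$. It is an $r$-matrix by \eqref{eq:Cross}. Undoing the conjugations
completes the proof.
\end{proof}

We turn to an $r$-matrix $r_\fs$ on a semisimple $\fs$ with nondegenerate
$\Omega_\fs=\sum c_k\Omega_k$, where the $\Omega_k$ are the inverse Killing forms of
the simple ideals. Choose an open half-plane whose boundary contains $0$ but no
$c_k$. Let $\fs_+$ be the sum of the ideals with $c_k$ in this half-plane, and let
$\fs_-$ be the sum of the others. Write $\Omega_\fs=\Omega_+-\Omega_-$ accordingly.

The skew part of $r_\fs$ enters the Yang--Baxter equation only against
$[\Omega_{\fs,12},\Omega_{\fs,23}]$, which does not see the sign of $\Omega_-$. Thus
$r^\dagger=r_\fs+\Omega_-$ is an $r$-matrix with the same skew part. Its symmetric
tensor $\Omega^\dagger=\Omega_++\Omega_-$ has all coefficients in the half-plane.

The classification of Belavin and Drinfeld \cite{BD}, which Delorme \cite{De}
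established for forms of this kind, says the following. There are a Cartan
subalgebra $\fh$, simple roots, and an isometric bijection
$\tau\colon\Gamma_1\to\Gamma_2$ between sets of simple roots, without periodic
points, such that
\begin{equation}\label{eq:BD}
 r^\dagger=r_0+\sum_{\alpha>0}e_\alpha\otimes f_\alpha
 +\sum_{\alpha>0,\;k\ge1}e_{\tau^k\alpha}\wedge f_\alpha .
\end{equation}
The root vectors are normalized by $\Omega^\dagger$, and $\tau$ is extended linearly
to the span of $\Gamma_1$. The last sum runs over the terms that are defined. The
tensor $r_0+r_{0,21}$ is the Cartan part of $\Omega^\dagger$, and
\begin{equation}\label{eq:Cartan}
 (\alpha\otimes1+1\otimes\tau\alpha)\,r_0=0\qquad\text{for }\alpha\in\Gamma_1 .
\end{equation}

Since $\tau^k\alpha-\alpha$ is nonzero and of height zero, we get
$\sigma:=\br(r_\fs)=\sum_{\alpha>0}[e_\alpha,f_\alpha]$. For simple $\alpha$ we have
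$\alpha(\sigma)=(\alpha,\alpha)$. So all positive roots take values in the half-plane
on $\sigma$, and $\sigma$ is regular. An element that preserves $r_\fs$ commutes with
$\sigma$. The stabilizer of $r_\fs$ is therefore
\[
 \fh_\tau=\{h\in\fh:\ \alpha(h)=(\tau\alpha)(h)\text{ for all }\alpha\in\Gamma_1\},
\]
and it contains $\sigma$.

\begin{proof}[Proof of Theorem~\ref{thm:Decomposition}]
By Lemma~\ref{lem:Splitting} we have $r=r_\fs+(m-m_{21})+r'$ with
$m\in\fs\otimes\fa'$, where $r_\fs$ and $r'$ are $r$-matrices on $\fs$ and $\fa'$.
Step~2 above, applied to $r'$, shows that $\br(r')$ lies in $F^1\fa'$ and is thus
nilpotent. So $\br(r)=\sigma+\br(r')$ is a Jordan decomposition. By
Lemma~\ref{lem:Canonical}, its semisimple part $\sigma$ preserves $r$. As $\sigma$ is
regular, this forces
\[
 m=\sum_a h_a\otimes y_a\qquad\text{with }h_a\in\fh
\]
and linearly independent $y_a\in\fa'$. The component of $\CYB(r)=0$ in
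$\fs\otimes\fs\otimes\fa'$ reads
\[
 \sum_a[r_\fs,h_a\otimes1+1\otimes h_a]\otimes y_a
 +\sum_{a,b}h_a\otimes h_b\otimes[y_a,y_b]=0 .
\]
The first sum has no component of $\fh$-weight zero, and the second has weight zero.
Hence $h_a\in\fh_\tau$.

It follows that $r''=r-r_\fs$ lies in $\fa''\otimes\fa''$, and \eqref{eq:Cross} shows
that it is an $r$-matrix. Its symmetric part is that of $r'$, so
Proposition~\ref{prop:Toral} applies to it. We let $\ft$ be spanned by the legs of
$\Xi$ and by $\fh_\tau$, which is central in $\fa''$.
\end{proof}

\section{Quantization: Exponential Polynomials}\label{sec:Quantization}

Fix an even Drinfeld associator $\Phi$, see \cite{Dr2}. Given an invariant symmetric
tensor $\Omega$, a \emph{twist} is a counital $J\in1+\hbar\,U\fa^{\otimes2}[[\hbar]]$
with
\[
 \Phi(\hbar\Omega_{12},\hbar\Omega_{23})\,(\Delta_0\otimes1)(J)\,(J\otimes1)
 =(1\otimes\Delta_0)(J)\,(1\otimes J),
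\]
where $\Delta_0$ is the usual coproduct. It makes $U\fa[[\hbar]]$ a quasitriangular
Hopf algebra with $\Delta=J^{-1}\Delta_0J$ and $R=J_{21}^{-1}e^{\hbar\Omega/2}J$. We
say that $J$ \emph{quantizes} $r$ if $R=1+\hbar r+O(\hbar^2)$. A gauge transformation
$J\mapsto\Delta_0(y)J(y^{-1}\otimes y^{-1})$ conjugates $R$ by $y\otimes y$.

We recall the twist of \cite[Part~II]{EK} for a double $\fd=\fg\oplus\fg^*$. Work in
Drinfeld's braided category of $\fd$-modules, with braiding $\beta$. Put
$c_{X,Y}=\beta_{Y,X}^{-1}$ and suppress the associativity constraints. For a character
$\chi$ of $\fg$, let $M_\chi$ be the $\fd$-module induced from $-\chi$, with generator
$1_\chi$, and let $\A_\chi$ be its dual. The map $1_\chi\mapsto1_0\otimes1_\chi$
dualizes to
\[
 \mu\colon\A_0\otimes\A_\chi\longrightarrow\A_\chi ,
\]
and $\A_0$ is a commutative algebra in the category. Put $I(N)=N^{\fg^*}[[\hbar]]$.
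For finite-dimensional $X$, evaluation at $1_\chi$ identifies $I(\A_\chi\otimes X)$
with $X[[\hbar]]$. The Etingof--Kazhdan twist acts by
\begin{equation}\label{eq:EK}
 J_{X,Y}(v\otimes w)=(\mu\otimes1\otimes1)(1\otimes c_{X,\A_0}\otimes1)(v\otimes w)
\end{equation}
for $v\in I(\A_0\otimes X)$ and $w\in I(\A_0\otimes Y)$.

By \cite[Sec.~8 and 10]{EK} this is a twist, $J=1+\frac\hbar2r+O(\hbar^2)$, and $J$ is
universal. That is, its $k$-th coefficient is a fixed linear combination of tensors
obtained from $r^{\otimes k}$ by permuting and multiplying legs. Pushing forward from
the double, we obtain a twist quantizing any $r$-matrix. It is invariant under
everything that preserves $r$. If $r$ is nilpotent, then $J^{\pm1}$ is polynomial in
$\hbar$ on $V\otimes V$, because its $k$-th coefficient lies in $F^k$. Compare
\cite[Sec.~5]{EG}.

Let $W$ be a finite-dimensional module. We call $0\neq\phi\in W^*$ an
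\emph{eigenform} of $r$ with \emph{eigenvalue} $\chi\in\fa$ if
$(\phi\otimes1)\,r=\phi\otimes\chi$. This means that $\phi$ is a joint eigenvector of
the left legs, so only finitely many eigenvalues occur for a given $W$.

\begin{lemma}\label{lem:EK}
Let $R$ belong to the Etingof--Kazhdan twist of $r$, and let $\phi$ be an eigenform
with eigenvalue $\chi$. Then $(\phi\otimes1)R=\phi\otimes C$, where $C$ depends only
on $\chi$.
\end{lemma}
\begin{proof}
We may work in the double, where $\chi\in\fg^*$ is a character of $\fg$. We use modules
over $\A_0$, a point of view found in \cite{Se}.

First, $\mu$ makes $\A_\chi$ an $\A_0$-module in Drinfeld's category. Indeed, $\chi$
normalizes $\fg$, so $\fg$ annihilates $\C[\chi]1_0\subseteq M_0$. The space
$1_0\otimes\C[\chi]1_0\otimes1_\chi$ is therefore annihilated by $\Omega_{12}$ and
preserved by $\Omega_{23}$. Hence $\Phi$ and its transpose fix
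$1_0\otimes1_0\otimes1_\chi$, which gives associativity.

For an $\A_0$-module $(N,\mu)$ and a finite-dimensional $Y$, define two maps
$I(N)\otimes I(\A_0\otimes Y)\to I(N\otimes Y)$ by
\begin{align*}
 j_N(n\otimes w)&=(\mu\,c_{N,\A_0}\otimes1)(n\otimes w),\\
 j'_N(n\otimes w)&=(\mu\otimes1)(1\otimes c_{Y,N})(w\otimes n).
\end{align*}
Both are natural in $N$. For $N=\A_0\otimes W$, commutativity of $\A_0$ and
\eqref{eq:EK} show that they are the actions of $J$ and of $e^{-\hbar\Omega/2}J_{21}$.
Thus $j_N'^{-1}j_N=R$ on $W\otimes Y$. For $N=\A_\chi$, both maps are the identity of
$Y$ modulo $\hbar$, and we put $C=j_N'^{-1}j_N$.

The form $\phi$ gives a $\fd$-linear map $W\to\A_\chi$, and so an $\A_0$-linear map
$\A_0\otimes W\to\A_\chi$. Applying $I$ to the latter returns $\phi$. Naturality now
gives the claim on $W\otimes Y$. This suffices, since finite-dimensional modules
separate the enveloping algebra.
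\end{proof}

To treat $r_\fs$, we compare this twist with an explicit one. Let
$\delta(x)=[x\otimes1+1\otimes x,r_\fs]$, and let $d$ be its extension to a
differential on $\Lambda\fs$. The equation $d\zeta=0$ is the linearization of the
Yang--Baxter equation at $r_\fs$ in the skew direction $\zeta$.

\begin{lemma}[Rigidity]\label{lem:Rigidity}
Every $\fh_\tau$-invariant $\zeta\in\Lambda^2\fs$ with $d\zeta=0$ lies in
$\Lambda^2\fh_\tau+\delta(\fh)$.
\end{lemma}
\begin{proof}
Invariance under $\sigma$ gives $\zeta\in\Lambda^2\fh\oplus(\fn_+\wedge\fn_-)$. The
vectors $\tau\alpha-\alpha$ with $\alpha\in\Gamma_1$ are linearly independent. Grade
$\fs$ by a real element $\gamma\in\fh$ on which they all equal $1$. Then
$d=d_0+d_1+\cdots$ by \eqref{eq:BD}. For positive roots $\alpha$ and $\beta$,
\[
 d_0e_\beta\in e_\beta\wedge(1\otimes\beta)r_0+\Lambda^2\fn_+,\qquad
 d_0f_\alpha\in f_\alpha\wedge(\alpha\otimes1)r_0+\Lambda^2\fn_- .
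\]
The term in $\Lambda^2\fn_+$ is nonzero unless $\beta$ is simple.

The lowest component $\zeta'$ of $\zeta$ satisfies $d_0\zeta'=0$. Suppose that it
contains $e_\beta\wedge f_\alpha$. The part of $d_0\zeta'$ in
$\Lambda^2\fn_+\wedge\fn_-$ shows that $\beta$ is simple. The part in
$e_\beta\wedge f_\alpha\wedge\fh$ shows $(\alpha\otimes1+1\otimes\beta)r_0=0$. By
invariance, $\beta-\alpha=\tau\nu-\nu$ for some $\nu$ in the span of $\Gamma_1$. Put
$\kappa=\alpha-\nu=\beta-\tau\nu$. Subtracting \eqref{eq:Cartan} gives
$(\kappa\otimes1+1\otimes\kappa)r_0=0$, so $\kappa=0$ by nondegeneracy. Hence
$\alpha\in\Gamma_1$ and $\beta=\tau\alpha$.

Thus either $\zeta'\in\Lambda^2\fh$, in degree $0$, or $\zeta'$ is a combination of the
$e_{\tau\alpha}\wedge f_\alpha$ with $\alpha\in\Gamma_1$, in degree $1$. In the first
case consider the part of $d\zeta$ in $e_{\tau\alpha}\wedge f_\alpha\wedge\fh$. By
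\eqref{eq:Cartan}, only $d_1\zeta'$ contributes. So the contraction of $\zeta'$ with
$\tau\alpha-\alpha$ vanishes, and $\zeta'\in\Lambda^2\fh_\tau$. We subtract this
cocycle. In the second case $\zeta'$ is the lowest component of some $\delta(\eta)$
with $\eta\in\fh$, which we subtract. What remains has no component of degree at
most $1$, and is therefore zero.
\end{proof}

\begin{proposition}[The Belavin--Drinfeld part]\label{prop:BD}
There is an $\fh_\tau$-invariant twist $J_\fs$ quantizing $r_\fs$ whose $R$-matrix
$R_\fs$ has the following properties.
\begin{enumerate}
\item[i.)] For every finite-dimensional $\fs$-module $V$ there is
$g\in1+\hbar\End(V)[[\hbar]]$, commuting with $\fh_\tau$ and with $\End_\fs(V)$, such
that the entries of $(g\otimes g)R_\fs^{\pm1}(g\otimes g)^{-1}$ on $V\otimes V$ are
exponential polynomials.
\item[ii.)] If $\phi$ is an eigenform of $r_\fs$ with eigenvalue $\chi$, then
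$\chi\in\fh_\tau$ and $(\phi\otimes1)R_\fs=\phi\otimes e^{\hbar\chi}$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1: an explicit twist.} By Drinfeld's theorem \cite{Dr1},
\cite[Ch.~XIX]{Ka}, there is an $\fh$-invariant twist $J_0$ for $\Omega^\dagger$ that
yields the Drinfeld--Jimbo algebra of $\fs$. Its $R$-matrix is $R_+R_-$, with one
factor for each of $\fs_\pm$.

Etingof, Schedler and Schiffmann \cite{ESS} construct an $\fh_\tau$-invariant twist
$F$ of this Hopf algebra such that $J'=J_0F$ quantizes $r^\dagger$. It is a finite
product of exponentials $e^{\hbar s}$ with $s\in\fh\otimes\fh$, and of
quasi-$R$-matrices of subdiagrams with a power of $\tau$ applied to one leg. Their
construction is applied to each sum of simple ideals whose $c_k$ are rational
multiples of one another. The isometry $\tau$ respects these blocks. By
\eqref{eq:Cartan}, the part of $r_0$ joining different blocks lies in
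$\Lambda^2\fh_\tau$ and contributes one more exponential.

Since $\Phi$ is even, $J'$ is also a twist for $\Omega_\fs$. As such it quantizes
$r_\fs$, with
\[
 R'=F_{21}^{-1}\,R_+\,(R_-)_{21}^{-1}\,F .
\]
Quasi-$R$-matrices and their inverses are defined over Lusztig's integral form
\cite[Ch.~24]{Lu}. So in weight bases of the integral forms of the simple modules,
$R'^{\pm1}$ has exponential polynomial entries. Thus $R'$ satisfies i.).

Order the weight basis of a product of two modules first by total $\gamma$-degree,
with $\gamma$ as in Lemma~\ref{lem:Rigidity}. Break ties by the weight of the first
factor, with heights counted positively on $\fs_+$ and negatively on $\fs_-$. Then
every factor of $R'$ is triangular. Hence all eigenvalues of $R'$ have the form
$e^{\hbar\lambda}$ with $\lambda\in\C$.

\emph{Step 2: comparison.} Let $J_{EK}$ be the Etingof--Kazhdan twist of $r_\fs$. We
claim that an $\fh_\tau$-invariant gauge transformation takes $J'$ to
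\[
 J_\fs=J_{EK}\,e^{\hbar^2\theta}\qquad\text{for some }\theta\in\Lambda^2\fh_\tau[[\hbar]] .
\]
Suppose the two sides agree modulo $\hbar^k$. The difference of their $k$-th
coefficients is an invariant $2$-cocycle of the coalgebra $U\fs$, whose second
cohomology is $\Lambda^2\fs$ \cite{Dr1}. After an invariant gauge transformation, the
difference is an invariant $\zeta\in\Lambda^2\fs$. The two $R$-matrices then differ by
$2\hbar^k\zeta+O(\hbar^{k+1})$.

If $k=1$, this gives $\zeta=0$. If $k\ge2$, the quantum Yang--Baxter equation in order
$k+1$ gives $d\zeta=0$. By Lemma~\ref{lem:Rigidity}, $\zeta=\zeta_0+\delta(\eta)$ with
$\zeta_0\in\Lambda^2\fh_\tau$ and $\eta\in\fh$. We absorb $\zeta_0$ into $\theta$. We
remove $\delta(\eta)$ by gauging $J'$ with $\exp(-2\hbar^{k-1}\eta)$. The process
converges $\hbar$-adically, which proves the claim and with it i.).

\emph{Step 3: eigenforms.} The connected group $\exp\fh_\tau$ permutes the finitely
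many eigenvalues, so it fixes each of them. We may therefore assume that $\phi$ is a
weight vector for $\fh_\tau$. Lemma~\ref{lem:EK} and
$R_\fs=e^{\hbar^2\theta}R_{EK}e^{\hbar^2\theta}$ give
$(\phi\otimes1)R_\fs=\phi\otimes C$ with $C=1+\hbar\chi+O(\hbar^2)$.

The identity $(1\otimes\Delta)R=R_{13}R_{12}$ shows that $C$ is group-like, so
$\log C$ is primitive. The leading coefficient of a primitive element lies in
$\ker\delta=\fh_\tau$, and the elements of $\fh_\tau$ are primitive. Hence
$C=e^{\hbar\chi(\hbar)}$ with $\chi(\hbar)\in\fh_\tau[[\hbar]]$. The eigenvalues of $C$
on any finite-dimensional module are among those of $R_\fs$. By Step~1,
$\chi(\hbar)$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Exponential}]
Decompose $r$ by Theorem~\ref{thm:Decomposition}, with $\Xi=\xi+\frac12\Omega_\fz$ and
$\Omega_n=r_n+r_{n,21}\in\fa'\otimes\fa'$. Let $J_n$ be the Etingof--Kazhdan twist of
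$r_n$. We claim that
\[
 J=J_\fs\,J_n\,e^{\hbar\xi/2}
\]
is a twist for $\Omega=\Omega_\fs+\Omega_n+\Omega_\fz$. The associator of $\Omega$ is the
product of the commuting associators of $\Omega_\fs$ and $\Omega_n$. The twist $J_\fs$
removes the first and leaves $\fa''$ primitive. Then $J_n$ removes the second and
leaves $\ft$ primitive. So $e^{\hbar\xi/2}$ is an abelian twist of the resulting Hopf
algebra, which proves the claim. The $R$-matrix of $J$ is
\begin{equation}\label{eq:R}
 R=e^{\hbar\xi/2}\,J_{n,21}^{-1}\,R_\fs\,e^{\hbar(\Omega_n+\Omega_\fz)/2}\,J_n\,e^{\hbar\xi/2}
 =1+\hbar r+O(\hbar^2).
\end{equation}

Take $g$ from Proposition~\ref{prop:BD} and put $\sR=(g\otimes g)R(g\otimes g)^{-1}$ on
$V\otimes V$. As $g$ commutes with $\fa''$, only the factor $R_\fs$ is affected. The
factors $J_n$, $J_{n,21}$ and $e^{\hbar\Omega_n/2}$ and their inverses are polynomial,
because $r_n$ is nilpotent. The remaining factors are exponentials of constant
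matrices.
\end{proof}

\begin{proposition}[Eigenforms survive]\label{prop:Eigenforms}
Let $W$ be a finite direct sum of tensor powers of $V$, and let $\phi\in W^*$ be an
eigenform of $r$. Then the $R$-matrix \eqref{eq:R} satisfies
$(\phi\otimes1)R\in\phi\otimes U\fa[[\hbar]]$.
\end{proposition}
\begin{proof}
Let $\chi$ be the eigenvalue. The algebra $\ft$ preserves $r_\fs$, $\Xi$ and $r_n$. As
in Step~3 above, it commutes with $\chi$, and every nonzero $\ft$-weight component
$\phi_\mu$ of $\phi$ is an eigenform with the same eigenvalue. Consequently,
\[
 (\phi_\mu\otimes1)(r_\fs+r_n)=\phi_\mu\otimes\bigl(\chi-\Xi(\mu)\bigr).
\]

We separate the two summands by contracting the right leg with $\eta\in\fs^*$, extended
by zero on $\fa'$. If $\eta$ vanishes on $\fh$, then $r_n$ does not contribute. If
$\eta$ vanishes on the root spaces, then $(1\otimes\eta)r_\fs$ lies in $\fh$. Moreover,
$\eta$ vanishes on the nilpotent elements of $\fa''$, so $(1\otimes\eta)r_n$ lies in
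$F^1\fa''$ and is nilpotent. These two elements commute. An eigenvector of their sum is
thus an eigenvector of each.

Hence $\phi_\mu$ is an eigenform of both $r_\fs$ and $r_n$, with eigenvalues
$\chi_{\fs,\mu}\in\fh_\tau$ and $\chi_{n,\mu}\in\fa''$. The latter commutes with $\ft$.
It is nilpotent, because $r_n$ acts nilpotently on $W\otimes V$. Therefore
\[
 \chi=\bigl(\chi_{\fs,\mu}+\Xi(\mu)\bigr)+\chi_{n,\mu}
\]
is the Jordan decomposition $\chi=\chi_{ss}+\chi_n$. In particular, its two terms do not
depend on $\mu$.

The eigenforms of $r_\fs$ with eigenvalue $\chi_{\fs,\mu}$ span an $\fa''$-module. When
we apply $\phi_\mu\otimes1$ to \eqref{eq:R}, Proposition~\ref{prop:BD} therefore lets us
replace $R_\fs$ by $1\otimes e^{\hbar\chi_{\fs,\mu}}$, which commutes with all other
factors. Lemma~\ref{lem:EK} gives
\[
 (\phi_\mu\otimes1)\,J_{n,21}^{-1}e^{\hbar\Omega_n/2}J_n=\phi_\mu\otimes C,
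\]
where $C$ depends only on $\chi_n$ and commutes with $\ft$. Altogether,
$(\phi_\mu\otimes1)R=\phi_\mu\otimes e^{\hbar\chi_{ss}}C$. Summing over $\mu$ proves the
claim.
\end{proof}

\section{Convergence: Entire Functions on $G$}\label{sec:Convergence}

We return to the setting of Theorem~\ref{thm:Strict}. Identify $\fd$ with $\rho(\fd)$,
and let $\fa$ be its algebraic hull. Let $U_\hbar$ be $U\fa[[\hbar]]$ with the Hopf
structure given by the twist $J$ above. It acts on $V[[\hbar]]$ through
$\varrho=g\rho g^{-1}$, so that $(\varrho\otimes\varrho)(R)=\sR$. We write
$\mathscr O=\Hol(\C)\subseteq\C[[\hbar]]$, and $\mathscr M\subseteq\C((\hbar))$ for the
field of meromorphic functions on $\C$.

Following \cite{FRT}, put $\ell=(1\otimes\varrho)(R)$ and $x=(\ell-1)/\hbar$. The entries
of $x$ satisfy
\[
 \Delta x_{kl}=x_{kl}\otimes1+1\otimes x_{kl}+\hbar\sum_mx_{km}\otimes x_{ml}.
\]
Modulo $\hbar$ they span $\fg$, because $\rho$ is faithful. Let $\mathcal U$ be the free
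$\mathscr O$-algebra on symbols $x_{kl}$, with this coproduct. The
$\C((\hbar))$-valued functions on words in the $x_{kl}$ form an algebra under
convolution. Via $\mathcal U\to U_\hbar$, the coefficients $t_{ij}$ of $\varrho$ are such
functions.

On $V^{\otimes n}\otimes V$, the matrix $\ell$ acts as a product of $n$ copies of $\sR$.
So every monomial in the $t_{ij}$ takes entire values on words. Its values at $\hbar=0$
are the Lie--Taylor coefficients at the unit of the same monomial in the $\rho_{ij}$.
These coefficients determine the function on $G$. Let $E$ be the
$\C[[\hbar]]$-algebra generated by the $t_{ij}$. Setting $\hbar=0$ thus defines a
surjection $E\to\Rep$.

\begin{lemma}[Classical limit]\label{lem:Limit}
The kernel of $E\to\Rep$ is $\hbar E$.
\end{lemma}
\begin{proof}
Let $\bar G$ be the Zariski closure of $\rho(G)$, and let $B_0$ be the invariant
bilinear form on $V$. By Chevalley's theorem, $\bar G$ is the stabilizer in $\GL(V)$ of
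a line $\C\phi_0\subseteq W^*$, where $W$ is a sum of tensor powers of $V$. Let $T$ be a
matrix of noncommuting variables, and let $T^W$ be the corresponding matrix on $W$. The
kernel of $\C\langle T_{ij}\rangle\to\Rep$ is generated by the entries of
\[
 T_1T_2-T_2T_1,\qquad T^{\mathsf T}B_0T-B_0,\qquad \phi_0T^W\wedge\phi_0 .
\]
Indeed, these equations define a closed subgroup scheme of $\GL(V)$ whose points are
those of $\bar G$, and group schemes over $\C$ are reduced.

Each of these relations lifts to $E$. Quasitriangularity gives
\begin{equation}\label{eq:RTT}
 \sR\,t_1t_2=t_2t_1\,\sR .
\end{equation}
The twist $J$ and the matrix $g$ identify tensor powers of the $U_\hbar$-module
$V[[\hbar]]$ with the classical tensor powers, by maps that are the identity modulo
$\hbar$. They carry $B_0$ and $\phi_0$ to forms $B\equiv B_0$ and $\phi\equiv\phi_0$.
The form $B$ is $U_\hbar$-invariant, so $t^{\mathsf T}Bt=B$. The form $\phi_0$ is an
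eigenform of $r$, since the left legs of $r$ span $\fg$. By
Proposition~\ref{prop:Eigenforms}, all $x_{kl}$ preserve the line spanned by $\phi$.
Hence $\phi\,t^W\wedge\phi=0$.

A polynomial in $T$ whose image in $\Rep$ vanishes is therefore the sum of a relation
of $E$ and a multiple of $\hbar$.
\end{proof}

Let $P_n$ be the $\mathscr M$-span of the monomials of degree at most $n$ in the
$t_{ij}$. Put
\[
 H_n=\{f\in P_n:\ f(u)\in\mathscr O\text{ for every word }u\},\qquad H=\bigcup_nH_n .
\]

\begin{proposition}[An entire family]\label{prop:Family}
$H$ is a Hopf algebra over $\mathscr O$, and it is free as an $\mathscr O$-module.
Setting $\hbar=0$ gives an isomorphism $H/\hbar H\cong\Rep$ of Hopf algebras, under
which $\hbar^{-1}[\,\cdot\,,\cdot\,]$ becomes the Poisson bracket.
\end{proposition}
\begin{proof}
\emph{Freeness.} Choose monomials $p_1,\dots,p_N$ forming a basis of $P_n$. The vectors
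$(p_i(u))_i$, with $u$ running through the words, generate a subsheaf $\mathcal V_n$ of
the trivial holomorphic bundle of rank $N$ over $\C$. It is the whole sheaf off the
zeros of a nonzero minor, and its stalks are free. So $\mathcal V_n$ is a vector bundle,
and $H_n$ is the module of sections of its dual. By definition, $H_{n-1}$ is saturated
in $H_n$, so it corresponds to a subbundle. Holomorphic vector bundles on $\C$ are
trivial, and their extensions split. Hence $H$ has a basis $f_0=1,f_1,f_2,\dots$ of which
an initial segment is a basis of each $H_n$.

\emph{Bialgebra structure.} We have $(ff')(u)=(f\otimes f')(\Delta u)$, so $H$ is closed
under products. The counit is evaluation on the empty word. The space $P_n$ is a
coalgebra with $(\Delta f)(u\otimes u')=f(uu')$. For $f\in H_n$ write
$\Delta f=\sum c_{ij}f_i\otimes f_j$ with $c_{ij}\in\mathscr M$. Near any point of $\C$,
the frame of $\mathcal V_n$ dual to the $f_i$ consists of holomorphic combinations of
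words. So $c_{ij}$ is locally a holomorphic combination of values $f(uu')$. It is
therefore entire.

\emph{Antipode.} An element $f\in P_n$ is a matrix coefficient of
$X=\bigoplus_{k\le n}V^{\otimes k}$. On $X\otimes V$, both $\ell$ and $\ell^{-1}$ act by
entire matrices. By the Cayley--Hamilton theorem, $\ell^{-1}$ acts as a polynomial in
$\ell$ with entire coefficients. The antipode of $U_\hbar$ satisfies
$S(x)=-x\ell^{-1}$. So for every word $u$, the element $S(u)$ acts on $X$ like an element
of $\mathcal U$. Hence $f\circ S$ is determined by the values of $f$ on words, and it is
entire on words if $f$ is.

The linear system $t^{\mathsf T}Bt=B$ has entire coefficients and an invertible solution
over $\C((\hbar))$. It thus has an invertible solution $B$ over $\mathscr M$. Then
$t\circ S=t^{-1}=B^{-1}t^{\mathsf T}B$, so composition with $S$ preserves $P_n$ and
therefore $H_n$. The Hopf algebra axioms are inherited from $U_\hbar$.

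\emph{Classical limit.} Every $f\in H$ takes values in $\C[[\hbar]]$, and
$\hbar^kf\in E$ for some $k$. Repeated use of Lemma~\ref{lem:Limit} gives $f\in E$. So
setting $\hbar=0$ maps $H$ into $\Rep$, and it maps onto because $t_{ij}\in H$. Its
kernel is $\hbar H$, by the definition of $H$. Finally, the first order of
\eqref{eq:RTT} is \eqref{eq:Bracket}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Strict}]
Let $\varphi_j\in\Rep$ be the value of $f_j$ at $\hbar=0$. These functions form a basis of
$\Rep$. Fix a relatively compact open set $U\subseteq G$ of Haar measure one. After a
constant triangular change of the $f_j$, we may assume that the $\varphi_j$ are
orthonormal in $L^2(U)$. Transporting the structure of $H$ along $f_j\mapsto\varphi_j$
gives Hopf algebra structures on $\Rep$ with entire structure constants. Each basis
element, or pair of basis elements, has only finitely many nonzero constants. These
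structures satisfy ii.) and iii.).

Let $K_1\subseteq K_2\subseteq\cdots$ be compact sets whose interiors exhaust $G$. We
define weights $w_j^{(p)}\ge1$ and norms
$q_p(\sum c_j\varphi_j)=\sum|c_j|w_j^{(p)}$ recursively, starting from $w_j^{(1)}=1$. Let
$w_j^{(p+1)}$ be at least $2^jw_j^{(p)}$ and $\max_{K_p}|\varphi_j|$. Let it also be at
least the maxima over $|\hbar|\le p$ and $i,k\le j$ of
\[
 q_p(\varphi_i\star_\hbar\varphi_k),\qquad (q_p\otimes q_p)(\Delta_\hbar\varphi_j),\qquad
 q_p(S_\hbar\varphi_j),\qquad|\varepsilon_\hbar(\varphi_j)| .
\]

Let $\mathscr F$ be the completion of $\Rep$. It is a K\"othe sequence space, and it is
nuclear because $\sum_jw_j^{(p)}/w_j^{(p+1)}<\infty$. The map $\mathscr F\to\Hol(G)$ is
continuous. It is injective, since the $c_j$ are the Fourier coefficients of
$\sum c_j\varphi_j$ in $L^2(U)$.

For $|\hbar|\le p$ we have $q_p(f\star_\hbar g)\le q_{p+1}(f)\,q_{p+1}(g)$. The Cauchy
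estimates then give
\[
 q_p\bigl(C_n(f,g)\bigr)\le p^{-n}\,q_{p+1}(f)\,q_{p+1}(g).
\]
Taking $p>R$ proves i.) for the product, and the other maps are treated in the same way.
The Hopf algebra identities and ii.) extend to $\mathscr F$ by continuity.
\end{proof}

\section{Vector Groups and the Special Linear Group}

The following examples show how the parts of Theorem~\ref{thm:Decomposition} arise.

\begin{example}[Linear Poisson structures]
Let $G=\mathfrak k^*$ be the dual of a Lie algebra, regarded as an additive group with its
linear bracket. Then $\fd=\mathfrak k\ltimes\mathfrak k^*$. Choose $V$ so that the abelian
ideal $\mathfrak k^*$ acts nilpotently. The canonical element is nilpotent for the
filtration of $V$ by powers of this ideal. We may take $r=r_n$, so $\sR$ is polynomial in
$\hbar$. The algebra $\Rep$ is the polynomial algebra, which is the starting point of
\cite{ESW}.
\end{example}

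\begin{example}[Opposite signs]
The double of the standard structure on $\mathrm{SL}_2(\C)$ is
$\mathfrak{sl}_2\oplus\mathfrak{sl}_2$, with opposite invariant forms on the two factors.
Up to Cartan terms,
\[
 r=(e_1+e_2)\otimes f_1-(f_1+f_2)\otimes e_2,\qquad
 r^\dagger=e_1\otimes f_1+e_2\otimes f_2+e_2\wedge f_1 .
\]
Here $r=r_\fs$, and $\tau$ sends the simple root of the first factor to that of the
second. So the change of sign leading to \eqref{eq:BD} is needed already for the simplest
quantum group.
\end{example}

\begin{example}[Powers and exponentials together]
Let $\fa=\mathfrak{sl}_2\oplus\C y$ act on $\C^2\otimes\C^2$, with $\mathfrak{sl}_2$ on the
first factor and $y\neq0$ nilpotent on the second. The $r$-matrix
$r=\frac14h\otimes h+e\otimes f+h\wedge y$ has $\Xi=0$ and $r_n=h\wedge y$. Formula
\eqref{eq:R} gives
\[
 \sR=e^{\hbar\,h\wedge y/2}\;e^{\hbar\,h\otimes h/4}
 \Bigl(1+\bigl(e^{\hbar/2}-e^{-\hbar/2}\bigr)\,e\otimes f\Bigr)\;e^{\hbar\,h\wedge y/2}.
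\]
Its entries contain products of powers of $\hbar$ with nonconstant exponentials.
\end{example}

\end{document}
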